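\documentclass[11pt,a4paper]{article}
\usepackage[margin=2.6cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newcommand{\eps}{\varepsilon}
\newcommand{\w}{\omega}
\newcommand{\ii}{\mathrm{i}}
\newcommand{\IR}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\Cin}{C_{\mathrm{in}}}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\newtheorem{Theorem}{Theorem}[section]
\newtheorem{Proposition}[Theorem]{Proposition}
\newtheorem{Lemma}[Theorem]{Lemma}
\newtheorem{Corollary}[Theorem]{Corollary}
\newtheorem{Assumption}[Theorem]{Assumption}
\theoremstyle{definition}
\newtheorem{Remark}[Theorem]{Remark}

\begin{document}

\title{Polarized wave packets beyond all orders:\\
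the Segur--Kruskal decay law for Klein--Gordon equations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A polarized wave packet whose envelope is a Schr\"odinger soliton persists forever according to every order of its modulated Fourier expansion. Segur and Kruskal predicted in 1987 that in a nonlinear Klein--Gordon equation such a packet nevertheless emits exponentially weak radiation, so that its amplitude decays like $1/\log t$. We prove this decay law for even finite-energy solutions in one space dimension, for generic odd analytic nonlinearities whose quintic coefficient satisfies an explicit inequality. On the whole line, the law holds in an integrated form for as long as the solution is locally close to a wave packet, whatever happens far away. All solutions that start close to a packet of amplitude $\eps$ have lifetime $e^{2\sqrt2\pi/\eps}$, up to powers of $\eps$. In a long but finite nonlinear medium, we follow an open set of solutions until the amplitude has dropped to an arbitrarily high power of its initial value, and we obtain the decay law with its exact constant.
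\end{abstract}

\section{Introduction}

The equation studied in this paper is the Klein--Gordon equation
\begin{equation}\label{KG}
u_{tt}-u_{xx}+u=g(u),\qquad g(u)=\tfrac13u^3-bu^5+O(u^7),\qquad x\in\IR,
\end{equation}
where $u$ is real-valued and $g$ is odd and real-analytic near $0$. If $u(t,x)=\eps U(\eps t,\eps x)$, then $(\eps U_t,-\eps U_x,U)$ solves a semilinear hyperbolic system of the kind considered by Baumstark, Jahnke \& Lubich \cite{BJL}, whose nonlinearity is trilinear up to relative order $\eps^2$.

\paragraph{Polarized wave packets.}
Wave packets of amplitude $\eps$ and width $1/\eps$ are described by a nonlinear Schr\"odinger equation (NLS) for times $t=O(\eps^{-2})$; see \cite{KSM,CL}. On the same time scale, \cite{BJL} constructs polarized solutions, which oscillate only with the harmonics of one carrier wave, up to an error of any prescribed order in $\eps$. The basic envelope is the NLS soliton. In the rest frame of the packet, which is reached by a Lorentz transformation, its modulated Fourier expansion begins with
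\begin{equation}\label{mfe}
\eps Q(\eps x)\cos\w t+O(\eps^3),\qquad Q(y)=2\sqrt2\sech y,\qquad \w=\sqrt{1-\eps^2}.
\end{equation}
The expansion is periodic in $t$ and localized in $x$ to all orders. Such packets are also called oscillons. We ask how long they really last and what becomes of them.

\paragraph{The third harmonic.}
The frequency $3\w$ belongs to the continuous spectrum, with wave number close to $\sqrt8$. The envelope couples to this wave number with a strength that is exponentially small in $\eps$. The formal argument of Segur \& Kruskal \cite{SK} (see also \cite{FFHM}), applied to an odd nonlinearity, predicts
\begin{equation}\label{SKlaw}
\dot\eps\approx-\Gamma e^{-2\sqrt2\pi/\eps},\qquad\text{and hence}\qquad \eps(t)\sim\frac{2\sqrt2\pi}{\log t}.
\end{equation}

\paragraph{Earlier work.}
The rigorous results on this mechanism concern time-periodic solutions. Such solutions with exponentially small nondecaying tails were constructed in \cite{GS,Lu}, and hypothetical small breathers are described in \cite{KM}. The closest work is that of Gomide, Guardia, Seara \& Zeng \cite{GGSZ}. They determined the exponentially small obstruction to a localized periodic solution in terms of a Stokes constant, and proved that this constant is generically nonzero. They also observed that cutting off the tails gives special finite-energy solutions that persist for exponentially long times, and they asked how small solutions behave in the energy space. We know of no earlier proof of an upper bound for the lifetime, or of a decay law. Radiation damping is understood when the coupling has finite order \cite{SW}, and exponentially weak radiation has been treated in a simplified model \cite{Wr}.

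\paragraph{The decay law.}
We prove \eqref{SKlaw} for the initial value problem in two settings. Theorem~\ref{thm.line} concerns \eqref{KG} itself and applies as long as the solution is close to a packet on a spatial window of polynomial length. It leads to the sharp exponent of the lifetime for an open set of data (Corollary~\ref{cor.life}). Theorem~\ref{thm.slab} concerns a nonlinear medium of finite length, and describes the decay of the packet with the exact constant $\Gamma$.

\paragraph{Method.}
Since the time scales are exponentially long, the estimates must not depend on the length of the time interval. We cut the line at a point $x=R$ outside the packet, and express both the deviation from the packet and the energy flux through $R$ in terms of the incoming wave at $R$. On the whole line, the incoming wave is in turn bounded by the momentum that accumulates in $x>R$. This requires no knowledge of the far field. The only exponentially precise input is the theorem of \cite{GGSZ}. We also use the explicit eigenfunctions of the linearized NLS \cite{Kaup}, the perturbation of its threshold resonance as in \cite{PKA,Ma}, and the virial technique of Kowalczyk, Martel \& Mu\~noz \cite{KMM}. Virial estimates were combined with linear smoothing estimates by Cuccagna \& Maeda \cite{CM}.

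\paragraph{Outline.}
The results are stated in Section~\ref{sec.result}. Section~\ref{sec.profile} collects bounds for the packet, and Section~\ref{sec.linear} treats the linearized equation. Section~\ref{sec.error} contains the error bound and the energy balance, and Section~\ref{sec.incoming} the bounds for the incoming wave. These are combined in Section~\ref{sec.proofs}.

\section{Statement of the main results}\label{sec.result}

All solutions are even in $x$, so we work on $x\ge0$ with $u_x(t,0)=0$. We write $\vec u=(u,u_t)$ and
\[
\|\vec u\|_I^2=\int_I(u^2+u_x^2+u_t^2)\,dx,\qquad
\|\cdot\|_R=\|\cdot\|_{[0,R]},\qquad \|\cdot\|_+=\|\cdot\|_{[0,\infty)} .
\]
If $\|\vec u(0)\|_+$ is small, then by conservation of energy the solution is global and $\|\vec u(t)\|_+\le2\|\vec u(0)\|_+$. We put
\[
\delta=\delta(\eps)=e^{-\sqrt2\pi/\eps},
\]
and denote by $\|\cdot\|_{\ell^1}$ the sum of the moduli of the Fourier coefficients of a periodic function. The following result is \cite[Theorems 1.3(2) and 1.4]{GGSZ} with $k=1$. The small parameter used there is $\eps/\w$, which changes $\delta$ by a factor $1+O(\eps)$.

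\begin{Proposition}[\cite{GGSZ}]\label{prop.ggsz}
There is a constant $\Cin=\Cin(g)$ with the following property. For small $\eps$, equation \eqref{KG} has solutions $u^s$ on $x\ge0$ and $u^u$ on $x\le0$ that contain only the harmonics $\sin n\w t$ with odd $n$ and satisfy
\[
\|u^{s,u}-\eps Q(\eps x)\sin\w t\|_{\ell^1}\le C\eps^3Q(\eps x).
\]
At $x=0$ the first harmonics of $\partial_xu^{s,u}$ vanish, and
\[
\big\|\,|\partial_t^2+1|^{1/2}(u^u-u^s)+\ii\partial_x(u^u-u^s)-4\sqrt2\,\Cin\,\delta\sin3\w t\,\big\|_{\ell^1}\le C\delta/|\log\eps| .
\]
For each $r>0$ we have $\Cin\ne0$ on an open dense set of nonlinearities $g=\frac13u^3+\sum_{k\ge2}g_ku^{2k+1}$, with respect to the norm $\sum|g_k|r^{2k+1}$.
\end{Proposition}

We define the wave packet with phase $\theta$ and amplitude parameter $\eps$ by
\[
\Phi(\theta,x;\eps)=u^s\big|_{\w t=\theta+\pi/2},\qquad \vec\Phi(\theta,\eps)=(\Phi,\w\Phi_\theta),\qquad x\ge0 .
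\]
It has the expansion \eqref{mfe}. Its even extension has an exponentially small corner at $x=0$.

\begin{Assumption}\label{ass.stokes} $\Cin\neq0$. \end{Assumption}

\begin{Assumption}\label{ass.b} $b>1/30$. \end{Assumption}

The value $1/30$ is the quintic coefficient of the sine-Gordon equation. Assumption~\ref{ass.b} says that the nonlinearity saturates more strongly, as does for instance $u^3/(3+u^2)$. The two assumptions hold together on an open dense subset of the half-space $b>1/30$.

\begin{Theorem}[Decay law on the line]\label{thm.line}
Under Assumptions~\ref{ass.stokes} and~\ref{ass.b} there are positive constants $N$, $C$, $E_*$, $\eps_*$ such that the following holds. Let $u$ solve \eqref{KG} with $E=\|\vec u(0)\|_+^2\le E_*$. Let $0<T\le\infty$, and suppose that there are continuous functions $\theta(t)$ and $\eps(t)\in(0,\eps_*]$ with
\begin{equation}\label{tube}
\|\vec u(t)-\vec\Phi(\theta(t),\eps(t))\|_{[0,\eps(t)^{-N}]}\le\eps(t)^N,\qquad 0\le t<T .
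\end{equation}
\begin{enumerate}
\item The amplitude decays at least as fast as \eqref{SKlaw} predicts, in the sense that
\[
\int_0^Te^{-2\sqrt2\pi/\eps(t)}\,dt\le CE .
\]
\item It decays no faster: with $\tau=t+e^{2\sqrt2\pi/\eps(0)}$,
\[
\eps(t)\ge\frac{2\sqrt2\pi}{\log\tau+4\log\log\tau+C},\qquad 0\le t<T .
\]
\item If $T=\infty$, then
\[
\eps(t)=\frac{2\sqrt2\pi}{\log t+O(\log\log t)}
\]
as $t\to\infty$ outside a set $\mathcal Z\subset[1,\infty)$ with $\int_{\mathcal Z}dt/t\le CE$.
\end{enumerate}
\end{Theorem}

Apart from the bound on the energy, nothing is assumed outside the window in \eqref{tube}. The energy there may be much larger than that of the packet.

\begin{Corollary}[Lifetime]\label{cor.life}
Under the same assumptions, let $\eps_0$ be small and let $u$ be any solution of \eqref{KG} with $\|\vec u(0)-\vec\Phi(\theta_0,\eps_0)\|_+\le\eps_0^{3N}$. Then $\min_\theta\|\vec u(t)-\vec\Phi(\theta,\eps_0)\|_+$ reaches the value $\eps_0^N$, and the first time $T_*$ at which it does satisfies
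\[
\eps_0^{6N}\,e^{2\sqrt2\pi/\eps_0}\le T_*\le C\eps_0\,e^{2\sqrt2\pi/\eps_0}.
\]
\end{Corollary}

A nonlinear medium of length $2L$ inside a linear one is described by the Hamiltonian equation
\begin{equation}\label{slab}
u_{tt}-u_{xx}+u=\mathbf 1_{\{|x|\le L\}}\,g(u),\qquad x\in\IR .
\end{equation}

\begin{Theorem}[Decay in a finite medium]\label{thm.slab}
Under Assumptions~\ref{ass.stokes} and~\ref{ass.b} there is $N$ such that the following holds for every $q\ge4$ and all sufficiently small $\eps_0$, depending on $q$. Let $\eps_0^{-4}\le L\le\eps_0^{-q}$, and let $u$ solve \eqref{slab} with $\|\vec u(0)-\vec\Phi(\theta_0,\eps_0)\|_+\le L^{-N}$. Then there are $T<\infty$ and $C^1$ functions $\theta,\eps$ on $[0,T]$ with $\eps(T)=L^{-1/3}$ such that, uniformly for $0\le t\le T$,
\[
\|\vec u(t)-\vec\Phi(\theta(t),\eps(t))\|_L\le L^{-N/2}
\]
and
\begin{equation}\label{exact}
\eps(t)^2e^{2\sqrt2\pi/\eps(t)}=\Big(1+O\Big(\frac1{|\log\eps_0|}\Big)\Big)\Big(\eps_0^2e^{2\sqrt2\pi/\eps_0}+2\sqrt2\pi\,\Gamma\,t\Big),
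\qquad \Gamma=\frac{3|\Cin|^2}{2\sqrt2}.
\end{equation}
\end{Theorem}

Formula \eqref{exact} is the integrated form of \eqref{SKlaw}. For $L=\eps_0^{-q}$ it is valid until the energy of the packet has fallen from order $\eps_0$ to order $\eps_0^{q/3}$.

\begin{Remark}[Limits of the results]
On the whole line we prove that solutions stay close to the packet only up to the time in Corollary~\ref{cor.life}. We do not prove that a solution satisfying \eqref{tube} with $T=\infty$ exists. The difficulty is that the emitted wave is subject to modulational instability, and we cannot exclude that it eventually sends a concentrated pulse back. This cannot happen for \eqref{slab}. Our assumptions exclude the $\phi^4$ model, whose nonlinearity is not odd, and the purely cubic equation, for which the computation in Lemma~\ref{lem.resolvent} indicates an internal mode.
\end{Remark}

\section{Bounds for the modulated Fourier expansion}\label{sec.profile}

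Throughout, $\eps$ is sufficiently small, $O(\eps^\infty)$ means $O(\eps^M)$ for every $M$, and $\sigma(y)=\sech^2y$. We write
\[
\Phi=\eps\,\phi(\theta,\eps x;\eps),\qquad \phi=\sum_{n\ge1\text{ odd}}\phi_n(y)\cos n\theta,\qquad J(\theta;\eps)=\Phi_x(\theta,0;\eps).
\]

\begin{Lemma}\label{lem.profile}
For all $i,j,l\ge0$,
\begin{equation}\label{phi.bound}
|\partial_\theta^i\partial_y^j(\eps\partial_\eps)^l(\phi-Q\cos\theta)|\le C\eps^2e^{-y/2}.
\end{equation}
With $c_5=\frac1{384}+\frac58b$ we have
\begin{equation}\label{phi.exp}
\begin{aligned}
\phi&=\phi_1\cos\theta-\tfrac1{96}\eps^2Q^3\cos3\theta+O(\eps^4e^{-y/2}),\\
\phi_1^2&=8\sigma+\tfrac{512}3c_5\eps^2(2\sigma-\sigma^2)+O(\eps^4e^{-y}).
\end{aligned}
\end{equation}
There is a real constant $\Theta$ with $\Theta^2=8|\Cin|^2$ such that
\begin{equation}\label{J}
\|J-\Theta\delta\cos3\theta\|_{\ell^1}\le C\delta/|\log\eps| .
\end{equation}
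All derivatives of $J$, and all $x$-derivatives of $\Phi$ of odd order at $x=0$, are $O(\eps^\infty)$.
\end{Lemma}

\begin{proof}
Let $G_n$ be the cosine coefficients of $\eps^{-3}g(\eps\phi)$, and let $\mu_n=\sqrt{n^2\w^2-1}/\eps$. For an exponentially decaying $\phi$ with $\phi_1'(0)=0$, equation \eqref{KG} is equivalent to
\[
-\phi_1''+\phi_1=G_1,\qquad
\phi_n=T_nG_n:=-\frac1{\mu_n}\int_0^\infty\sin(\mu_nr)\,G_n(y+r)\,dr\quad(n\ge3).
\]
We use the Banach algebras $\mathcal X^m$ with norms $\sum_{i+j\le m}\sup_ye^{y/2}\sum_nn^i|\partial_y^j\phi_n(y)|$. The operator $T=(T_n)$ commutes with $\partial_y$ and has norm $O(\eps)$ on $\mathcal X^m$. The linearization $-\partial_y^2+1-6\sigma$ of the first equation is invertible in these spaces under the Neumann condition, since its only decaying null function is $Q'$. The linearized system is therefore triangular up to $O(\eps)$ and uniformly invertible. The contraction principle gives a solution at distance $O(\eps)$ from $Q\cos\theta$ in $\mathcal X^m$, which is unique in a fixed neighbourhood in $\mathcal X^0$. By uniqueness, both $u^s(x)$ and $u^u(-x)$ are given by this solution. Hence $u^u-u^s=0$ and $\partial_x(u^u-u^s)=-2J$ at $x=0$, and \eqref{J} follows from Proposition~\ref{prop.ggsz}.

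Since $T_n$ inverts $-\partial_y^2-\mu_n^2$,
\[
T_n=-\mu_n^{-2}(1+T_n\partial_y^2),\qquad
\mu_n\partial_{\mu_n}T_n=2\mu_n^2T_n^2=-2(T_n+T_n^2\partial_y^2).
\]
Thus $(\eps\partial_\eps)^lT=O(\eps^2)$ from $\mathcal X^{m+2l+2}$ to $\mathcal X^m$. As $m$ is arbitrary, differentiation of the system gives \eqref{phi.bound}. The first identity and $G_3=Q^3/12+O(\eps^2)$ give the first line of \eqref{phi.exp}. It follows that
\[
-\phi_1''+\phi_1-\tfrac14\phi_1^3+c_5\eps^2\phi_1^5=O(\eps^4).
\]
With right-hand side zero, this equation has an even solution whose square is
$16/\big(1+(1-\frac{256}3c_5\eps^2)^{1/2}\cosh2y\big)$. That solution differs from $\phi_1$ by $O(\eps^4e^{-y/2})$, which gives the second line.

The derivatives of $J$ are $O(\eps^\infty)$ by interpolation between \eqref{J} and \eqref{phi.bound}. Finally, $\Phi_{xx}=\w^2\Phi_{\theta\theta}+\Phi-g(\Phi)$ shows that every term in an odd $x$-derivative of $\Phi$ at $0$ contains a factor $\partial_\theta^iJ$.
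\end{proof}

Let $\cE(\eps)$ be the energy $\int_0^\infty\big(\frac12(u_t^2+u_x^2+u^2)-\int_0^ug\big)\,dx$ of $\vec\Phi(0,\eps)$. By \eqref{phi.bound},
\begin{equation}\label{energy}
\cE(\eps)=4\eps+O(\eps^3),\qquad \cE'(\eps)=4+O(\eps^2).
\end{equation}
The energy of $\vec\Phi(\theta,\eps)$ is $\cE(\eps)+O(\delta)$, because its flux through $x=0$ is $O(\delta)$.

\section{Bounds for the linearized equation}\label{sec.linear}

\subsection{Scales and boundary operator}

We fix $p\ge4$ and consider lengths $R$ with
\begin{equation}\label{R}
\tfrac12\eps^{-3}\le R\le2\eps^{-p}.
\end{equation}
For $x\ge R/2$, the function $\Phi$ and its derivatives are then $O(\delta^3)$, both pointwise and in $L^2$. Constants $C$ depend only on $g$ and $p$. The letter $P$ stands for a power of $R$ whose exponent is an absolute constant and may change from line to line. We put
\[
S=R^{N_1},\qquad \rho=S^{-10},
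\]
where $N_1\ge100$ is so large that each of the finitely many $P$ below is at most $S^{1/100}$.

Let $\hat v(\Omega)=(2\pi)^{-1/2}\int e^{\ii\Omega t}v\,dt$. Let $\kappa(\Omega)=\sqrt{1-\Omega^2}$ be the branch with positive real part for $\im\Omega>0$, extended continuously to real $\Omega$. The \emph{incoming wave} at $x=R$ is
\begin{equation}\label{B}
\cB v=\Big(v_x+v_t+\int_0^\infty\beta(s)\,v(t-s)\,ds\Big)\Big|_{x=R},\qquad
\widehat{\cB v}=(\hat v_x+\kappa\hat v)|_{x=R}.
\end{equation}
Here $s\beta(s)$ is the Bessel function of order one, so that $|\beta(s)|\le C\langle s\rangle^{-3/2}$.

In this section $\eps$ is constant and $V=g'(\Phi(\w t,x;\eps))$. We study
\[
\cT v:=\big(v_{tt}-v_{xx}+v-Vv,\ v_x|_{x=0},\ \cB v\big)=(F,j,a)
\]
on $\cD=\{v\in H^1(\IR\times(0,R)):v_{tt}-v_{xx}\in L^2\}$. The data $(F,j,a)$ are measured in $L^2$. For a time interval $I$ let
\[
\|v\|_{X(I)}=\sup_{t\in I}\|\vec v(t)\|_R+\sup_{0\le x\le R}\|(v,v_t,v_x)(\cdot,x)\|_{L^2(I)} .
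\]
The energy estimate for the wave operator, used first in $x$ and then in $t$, gives
\begin{equation}\label{trace}
\|v\|_{X(\IR)}\le P\big(\|v\|_{H^1}+\|v_{tt}-v_{xx}\|_{L^2}\big),\qquad v\in\cD .
\end{equation}

Let $\eta$ be a smooth cutoff with bounded derivatives that equals $1$ on $[0,R-1]$ and $0$ near $R$. Put
\[
\Sigma\big((z_1,z_2),(v_1,v_2)\big)=\int_0^R\eta\,(z_1v_2-z_2v_1)\,dx,\qquad
\Lambda v=\big(\Sigma(\partial_\theta\vec\Phi,\vec v),\ \Sigma(\partial_\eps\vec\Phi,\vec v)\big).
\]
By \eqref{phi.bound},
\begin{equation}\label{nondeg}
\Sigma(\partial_\theta\vec\Phi,\partial_\eps\vec\Phi)=4+O(\eps^2).
\end{equation}
With $\w'=d\w/d\eps$, the functions $\Phi_\theta$ and $\Phi_\eps+t\w'\Phi_\theta$ solve the linearized equation. Their $x$-derivatives at $0$ are derivatives of $J$. Integration by parts therefore gives
\begin{equation}\label{ode}
\begin{aligned}
\tfrac{d}{dt}\Lambda_1v&=\textstyle\int\eta\,\Phi_\theta F\,dx-\Phi_\theta|_{x=0}\,j+O(\eps^\infty)\|\vec v\|_R,\\
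\tfrac{d}{dt}\Lambda_2v+\w'\Lambda_1v&=\textstyle\int\eta\,\Phi_\eps F\,dx-\Phi_\eps|_{x=0}\,j+O(\eps^\infty)\|\vec v\|_R .
\end{aligned}
\end{equation}

\subsection{Equations for the harmonics}

For $|\re\lambda|\le\w$, $\im\lambda\ge0$ and odd $n\in\mathbb Z$, put $\Omega_n=n\w+\lambda$, $\kappa_n=\kappa(\Omega_n)$ and $v_n(x)=\hat v(\Omega_n,x)$, and likewise for the data. We write $|\cdot|$ for the $\ell^2$ norm in $n$. Since $V$ has only even harmonics, $\cT v=(F,j,a)$ becomes
\begin{equation}\label{fibre}
-v_n''+\kappa_n^2v_n=(Vv)_n+F_n,\qquad v_n'(0)=j_n,\qquad v_n'(R)+\kappa_nv_n(R)=a_n .
\end{equation}
Here $V$ acts as a real symmetric convolution matrix of norm at most $C\eps^2e^{-\eps x}$. Let $\mu$ be the measure $F\,dx$ plus the point masses $-j$ at $0$ and $a$ at $R$, and let $|\mu|$ be its total variation. If all $\kappa_n\neq0$, then
\begin{equation}\label{green}
v_n(x)=\int_0^R\frac{e^{-\kappa_n|x-x'|}+e^{-\kappa_n(x+x')}}{2\kappa_n}\,\big((Vv)_n\,dx'+d\mu_n\big).
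\end{equation}
For $|n|\ge3$ we have $|\kappa_n|\ge\max(3/2,c|n|)$. In the next lemma, a subscript $\gamma$ on a norm means that the function is multiplied by $e^{-\gamma t}$ and that the time interval is $\IR$.

\begin{Lemma}\label{lem.resolvent}
For $0<\gamma\le1$ and $v\in e^{\gamma t}\cD$ we have
$\|v\|_{X,\gamma}\le P(\|\cT v\|_{L^2,\gamma}+\|\Lambda v\|_{L^2,\gamma})$.
\end{Lemma}

\begin{proof}
(a) \emph{Reduction.} Let $\im\lambda=\gamma$ and $[v]=\sup_x\langle\eps x\rangle^{-2}|v(x)|$. By \eqref{green},
\begin{equation}\label{basic}
|v'(x)|+|(\kappa_nv_n(x))_n|\le C(\eps[v]+|\mu|).
\end{equation}
In view of Plancherel's identity and \eqref{trace}, it is enough to show that solutions of \eqref{fibre} satisfy $[v]\le\eps^{-10}(|\mu|+|\widehat{\Lambda v}(\lambda)|)$. Note that $\widehat{\Lambda v}(\lambda)$ is a linear functional of $(v_n)$. If this bound fails, there is a sequence $\eps\to0$ with solutions for which $[v]=1$ and $|\mu|+|\widehat{\Lambda v}(\lambda)|\le\eps^{10}$. We pass to subsequences freely, and from now on primes refer to $y=\eps x$.

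Let $s_\pm=\kappa_{\pm1}/\eps$. By \eqref{basic}, the harmonics $|n|\ge3$ are $O(\eps)$, while $v_{\pm1}'$ and $s_\pm v_{\pm1}$ are bounded. If $|\lambda|/\eps^2\to\infty$, then $|s_\pm|\to\infty$ and hence $[v]\to0$, which is impossible. So we may assume that $2\lambda/\eps^2\to z$ and that $s_\pm$ converge. By the Arzel\`a--Ascoli theorem, $(v_1,v_{-1})$ converges in the weighted norm to a nonzero solution $\Psi=(\Psi_1,\Psi_2)$ of
\begin{equation}\label{nls}
-\Psi''+\begin{pmatrix}s_+^2&0\\0&s_-^2\end{pmatrix}\Psi-\begin{pmatrix}4\sigma&2\sigma\\2\sigma&4\sigma\end{pmatrix}\Psi=0,\qquad s_\pm^2=1\mp z,\quad\re s_\pm\ge0 .
\end{equation}
It satisfies $\Psi'(0)=0$. By \eqref{green} it is also \emph{outgoing}, which means that $\Psi=O(\langle y\rangle)$ and that $\Psi_1'+s_+\Psi_1$ and $\Psi_2'+s_-\Psi_2$ are $O(e^{-y/2})$.

(b) \emph{The limit problem.} The Wronskian $\Psi\cdot\widetilde\Psi'-\Psi'\cdot\widetilde\Psi$ is a nondegenerate form on the four-dimensional solution space of \eqref{nls}, and it vanishes on pairs of outgoing solutions. These therefore form a space of dimension at most two. Direct substitution shows that
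\[
\Psi^+=e^{-s_+y}\big((s_++\tanh y)^2,\,-\sigma\big),\qquad
\Psi^-=e^{-s_-y}\big(-\sigma,\,(s_-+\tanh y)^2\big)
\]
are a basis of it. Their derivatives at $0$ are $s_+(s_-^2,1)$ and $s_-(1,s_+^2)$, with determinant $-s_+s_-z^2$. Hence $z\in\{0,1,-1\}$.

If $z=0$, then $\Psi$ is a nonzero multiple of $(\sech y,-\sech y)$, which is the limit of a multiple of $\Phi_\theta/\eps$. By \eqref{nondeg}, $\eps\widehat{\Lambda_2v}(\lambda)$ then has a nonzero limit. This is a contradiction.

(c) \emph{The threshold.} By symmetry it remains to exclude $z=1$. In this case $s_+\to0$, and after normalization $\Psi=(1-\sigma,-\sigma)$. We return to $\eps>0$ and expand to second order. By \eqref{phi.exp}, up to $O(\eps^4e^{-y})$ the Fourier coefficients of $V/\eps^2$ of orders $0$ and $\pm2$ are
\[
\tfrac12\phi_1^2-120\,b\,\eps^2\sigma^2\qquad\text{and}\qquad\tfrac14\phi_1^2-128\,c_5\eps^2\sigma^2 .
\]
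The remaining part of $V/\eps^2$ is $O(\eps^2e^{-y})$. In \eqref{green} with $|n|\ge3$ we integrate twice by parts in the terms that contain $v_{\pm1}$. This is possible because $e^{-y}v_{\pm1}''$ is bounded in $L^1$. The terms that contain higher harmonics carry a factor $O(\eps)$. We obtain, uniformly in $y$,
\[
v_{\pm3}=-\tfrac14\eps^2\sigma v_{\pm1}+O(\eps^3),\qquad |(v_n)_{|n|\ge5}|=O(\eps^3).
\]
Moreover $s_+^2+s_-^2=2-2\lambda^2/\eps^2=2-(\frac12+o(1))\eps^2$. Let $H$ be the operator in \eqref{nls}, with the actual value of $s_+$ and with $s_-^2$ replaced by $2-s_+^2$. Then $\mathsf v=(v_1,v_{-1})$ satisfies
\[
H\mathsf v-\eps^2\begin{pmatrix}0&0\\0&\frac12+o(1)\end{pmatrix}\mathsf v
-\frac{64}3c_5\eps^2\begin{pmatrix}8\sigma-13\sigma^2&4\sigma-8\sigma^2\\4\sigma-8\sigma^2&8\sigma-13\sigma^2\end{pmatrix}\mathsf v=O(\eps^3)\quad\text{in }L^1 .
\]
We multiply by the bounded solution $\Psi^+$ of $H\Psi^+=0$ and integrate over $[0,\eps R]$. The boundary term at $\eps R$ is $O(\eps^3)$ by the boundary condition in \eqref{fibre}. The one at $0$ is $-\mathsf v(0)\cdot(\Psi^+)'(0)+O(\eps^3)=s_+(1+o(1))+O(\eps^3)$. Therefore
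\begin{equation}\label{jost}
s_+(1+o(1))+\eps^2(\nu+o(1))=0,
\end{equation}
where
\[
\nu=-\frac12\int_0^\infty\sigma^2\,dy-\frac{64}3c_5\int_0^\infty(8\sigma-37\sigma^2+66\sigma^3-42\sigma^4)\,dy .
\]
The integrals of $\sigma,\sigma^2,\sigma^3,\sigma^4$ are $1,\frac23,\frac8{15},\frac{16}{35}$. Thus
\[
\nu=-\frac13+\frac{128}9c_5=\frac{80}9\Big(b-\frac1{30}\Big)>0,
\]
and \eqref{jost} contradicts $\re s_+\ge0$.
\end{proof}

\begin{Lemma}\label{lem.causal}
Let $I=[t_0,t_1]$ have length at most $3S$, and let $v\in\cD$ vanish for $t\le t_0$. Then
\[
\|v\|_{X(I)}\le P\big(\|\cT v\|_{L^2(I)}+\|\Lambda v\|_{L^2(I)}+|\Lambda v(t_1)|\big).
\]
\end{Lemma}

\begin{proof}
We normalize the weights to be $1$ at $t_0$. For $w\in e^{\gamma t}\cD$, \eqref{ode} gives
\[
\|\Lambda w\|_{L^2,\gamma}\le\gamma^{-2}\big(P\|\cT w\|_{L^2,\gamma}+O(\eps^\infty)\|w\|_{X,\gamma}\big).
\]
By Lemma~\ref{lem.resolvent}, $\|w\|_{X,\gamma}\le PS^2\|\cT w\|_{L^2,\gamma}$ for $1/(2S)\le\gamma\le1$. For $\gamma\ge1$ all $|\kappa_n|\ge1$, so \eqref{green} can be solved by a Neumann series, with $L^2$ bounds that are uniform in $\gamma$. By the method of continuity, $e^{-\gamma t}\cT e^{\gamma t}:\cD\to L^2$ is invertible for $\re\gamma\ge1/(2S)$.

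For square integrable data that vanish for $t\le t_0$, the resulting solution is holomorphic in $\gamma$ and depends only on $\re\gamma$. It is therefore independent of $\gamma$. Letting $\gamma\to\infty$, we see that it vanishes as long as the data do. Consequently $\tilde v=\cT^{-1}(\mathbf 1_{t\le t_1}\cT v)$ coincides with $v$ for $t\le t_1$.

By \eqref{nondeg} there is a linear combination $Z$ of $\Phi_\theta$ and $\Phi_\eps+(t-t_1)\w'\Phi_\theta$ with $\Lambda Z(t_1)=\Lambda v(t_1)$. Let $\chi$ rise from $0$ to $1$ on $[t_1,t_1+1]$. Put $w=\tilde v-\chi Z$ and $\gamma=1/S$. For $t\ge t_1$, the function $\Lambda(\tilde v-Z)$ solves \eqref{ode} with initial value zero, and the right-hand side contains only terms with a factor $O(\eps^\infty)$. Hence
\[
\|\cT w\|_{L^2,\gamma}+\|\Lambda w\|_{L^2,\gamma}\le\|\cT v\|_{L^2(I)}+\|\Lambda v\|_{L^2(I)}+P|\Lambda v(t_1)|+O(\eps^\infty)\|\tilde v\|_{X,\gamma}.
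\]
The last term is at most $\|\cT v\|_{L^2(I)}$. Now apply Lemma~\ref{lem.resolvent} to $w$, which equals $v$ on $I$.
\end{proof}

\subsection{Energy flux}

Fix an even function $\chi_*\in C_c^\infty(-\frac34,\frac34)$ that is nonincreasing on $[0,\infty)$ and satisfies $\sum_{l\in\mathbb Z}\chi_*(\cdot-l)^2=1$. In the next lemma $\|\cdot\|$ is the $L^2$ norm. The first three error terms contain no factor $P$, which is essential later.

\begin{Lemma}\label{lem.flux}
Let $\chi=\chi_*((t-t_0)/S)$ and $\Delta=\delta\|\chi\|$. Let $v\in\cD$ be real with $\cT v=(F,-\chi J(\w t),a)$, and put $\bar m=\|v\|_{X(\IR)}+\Delta+\|F\|$. Then
\[
\Big|-\int v_tv_x|_{x=R}\,dt-4\Gamma\Delta^2\Big|\le C\Big(\frac{\Delta^2}{|\log\eps|}+\Delta\|a\|+\eps^2\|a\|^2\Big)+P\bar m\big(\|F\|+S^{-1}\bar m\big).
\]
\end{Lemma}

\begin{proof}
We use \eqref{fibre} for real $\lambda$, omitting the finitely many values where some $\kappa_n$ vanishes. By Plancherel's identity the flux is
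\[
\int_{-\w}^{\w}\sum_n\Omega_n\cN_n\,d\lambda,\qquad \cN_n=\im(\bar v_nv_n')(R).
\]
For fixed $\lambda$ put $m=\sup_x|v|+|j|+|a|$ and $f=\int_0^R|F|\,dx+S^{-1}m$.

(a) \emph{Separation of wave numbers.} By Lemma~\ref{lem.profile}, the $k$th $x$-derivative of $V$ is $O(\eps^{k+2}e^{-\eps x})$, and the odd derivatives are $O(\eps^\infty)$ at $x=0$. Hence the even extension of $\mathbf 1_{x\le R}V$ differs by $O(\eps^\infty)$ in $L^1_xL^\infty_t$ from a function $V^\flat$ whose spatial Fourier transform is supported in $[-\sqrt\eps,\sqrt\eps]$. Extend $v_n$ by $v_n(R)e^{-\kappa_n(x-R)}$ to $x>R$, and then evenly. With $K_n=e^{-\kappa_n|x|}/(2\kappa_n)$, formula \eqref{green} becomes
\[
v=v^0+K*(V^\flat v+\mu'),\qquad v^0_n=a_n\big(K_n(\cdot-R)+K_n(\cdot+R)\big),\qquad|\mu'|\le C(|j|+f).
\]
Fix $M$ with $\eps^M\le S^{-1}$. Choose even $\psi_0,\dots,\psi_{M+1}\in C_c^\infty(-1,1)$ with $\psi_0=1$ near $0$ and $\psi_{i+1}=1$ near the support of $\psi_i$. Let $\Pi_i=1-\psi_i(-\ii\partial_x)$. Since $|K_n'|\le\frac12$, the functions $\Pi_iK_n$ are bounded uniformly in $n$ and $\lambda$. Since $\Pi_{i+1}(V^\flat v)=\Pi_{i+1}(V^\flat\Pi_iv)$,
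\[
\sup|\Pi_{i+1}(v-v^0)|\le C\eps\sup|\Pi_iv|+C(|j|+f),\qquad \sup|\Pi_iv^0|\le C|a| .
\]
Iteration gives, with $\Pi=\Pi_{M+1}$,
\begin{equation}\label{born}
\sup|\Pi(v-v^0)|\le C(\eps|a|+|j|+f).
\end{equation}

(b) \emph{The harmonics $|n|\ge3$.} Here $\kappa_n=-\ii k_n$, where $k_n=\operatorname{sign}(\Omega_n)\sqrt{\Omega_n^2-1}$. Put
\[
\tilde a_n=a_ne^{\ii k_nR},\qquad h_n=\int_0^R\cos(k_nx)\,(Vv+F)_n\,dx .
\]
Testing \eqref{fibre} with $\cos k_nx$ gives $(v_n'+\ii k_nv_n)(R)\,e^{-\ii k_nR}=-\tilde a_n+2(j_n-h_n)$. Since $4k_n\cN_n=|(v_n'+\ii k_nv_n)(R)|^2-|a_n|^2$, we get
\begin{equation}\label{Nn}
k_n\cN_n=|j_n-h_n|^2-\re\big(\overline{\tilde a_n}\,(j_n-h_n)\big).
\end{equation}
The spatial Fourier transform of $V^\flat(1-\Pi)v$ vanishes at $\pm k_n$. Let $\varsigma(x)=\eps^2\sigma(\eps x)$. By \eqref{born} and \eqref{phi.bound},
\[
h_n=\int_\IR\varsigma\cos(k_nx)\,\Pi\big(2v_n^0+v^0_{n-2}+v^0_{n+2}\big)\,dx+O(\eps^2|a|+\eps|j|+f)\qquad\text{in }\ell^2 .
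\]
For $n'=n\pm2$ we test the equation of $\Pi v^0_{n'}$ with $\varsigma\cos k_nx$. Its source is concentrated near $\pm R$, so
\[
(\Omega_n^2-\Omega_{n'}^2)\int\varsigma\cos(k_nx)\,\Pi v^0_{n'}=\int\big(\varsigma''\cos k_nx-2k_n\varsigma'\sin k_nx\big)\,\Pi v^0_{n'}+O(\eps^\infty|a_{n'}|).
\]
As $|\Omega_n^2-\Omega_{n'}^2|\ge|k_n|$, these terms contribute $O(\eps^2|a|)$ to $h$. On $|x|\le R/2$ we have $\Pi v_n^0=\ii k_n^{-1}\tilde a_n\cos k_nx+O(\eps^\infty|a_n|)$. Hence
\[
h_n=\ii\alpha_n\tilde a_n+O(\eps^2|a|+\eps|j|+f)\qquad\text{with real }\alpha_n=O(\eps).
\]
The term $\ii\alpha_n\tilde a_n$ drops out of the real part in \eqref{Nn}. Therefore
\begin{equation}\label{high}
\sum_{|n|\ge3}\big|k_n\cN_n-|j_n|^2\big|\le C\big(\eps|j|^2+|j||a|+\eps^2|a|^2+f(m+f)\big).
\end{equation}

(c) \emph{The harmonics $n=\pm1$.} Suppose that $|\Omega_n|\le1-\eps^2/4$, so that $\kappa_n\ge\eps/2$. By \eqref{green}, $v_n(R)$ is a real multiple of $a_n$ up to $O(Pf)$, and hence $\cN_n=\im(\bar v_n(R)a_n)=O(Pfm)$. This covers both harmonics if $|\lambda|\le\eps^2/4$, and at least one of them otherwise. The remaining one is determined by the identity
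\[
\sum_n\cN_n=\im\sum_n\Big(\bar v_n(0)j_n-\int_0^R\bar v_nF_n\,dx\Big)=O\big(m(|j|+f)\big),
\]
which follows from the symmetry of $V$. It is thus bounded by the right-hand side of \eqref{high} plus $Cm|j|+Pfm$.

(d) \emph{Integration in $\lambda$.} By \eqref{J} and the scaling of $\chi$, the part of $j=-\chi J$ with $|\lambda|>\eps^2/4$ has norm at most $PS^{-1}\Delta$. The quotients $\Omega_n/k_n$ are bounded for $|n|\ge3$. So all the errors above are admissible. Again by \eqref{J},
\[
\int\sum_{|n|\ge3}\frac{\Omega_n}{k_n}|j_n|^2\,d\lambda=\Big(\frac3{\sqrt8}\cdot\frac{\Theta^2}2+O\Big(\frac1{|\log\eps|}\Big)\Big)\Delta^2,
\]
and $3\Theta^2/(2\sqrt8)=4\Gamma$.
\end{proof}

\section{Error bound and energy balance}\label{sec.error}

In this section $u$ is a small-energy solution of \eqref{KG}, or of \eqref{slab} with $L=R$. We assume that there are continuous functions $\theta(t),\eps(t)$ with
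\begin{equation}\label{hyp}
\|\vec u(t)-\vec\Phi(\theta(t),\eps(t))\|_R\le\rho,\qquad \eps(t)^{-3}\le R\le\eps(t)^{-p},\qquad0\le t\le T .
\end{equation}

\subsection{Equations for phase and amplitude}

We first remove the forcing that $J$ causes in \eqref{ode}. Let $\xi=(\xi_1,\xi_2)$ be the $2\pi$-periodic solution of
\[
\w\,\partial_\theta\xi_1=\Phi_\theta|_{x=0}\,J,\qquad \w\,\partial_\theta\xi_2+\w'\xi_1=\Phi_\eps|_{x=0}\,J
\]
for which $\xi_2$ has mean zero. The first equation is solvable because its right-hand side is odd in $\theta$, and the second one fixes the mean of $\xi_1$. We have $|\xi|\le P\delta$, and the derivatives of $\xi$ are $O(\eps^\infty)$.

Let $\vec v=\vec u-\vec\Phi(\theta,\eps)$. By \eqref{nondeg} and the implicit function theorem, we can change the parameters by at most $P(\|\vec v(t)\|_R+\delta)$ so that
\begin{equation}\label{orth}
\Lambda\vec v=\xi(\theta,\eps).
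\end{equation}
We use these \emph{adjusted} parameters in this and the next section. They are $C^1$ in $t$ and satisfy \eqref{R}, and $\|\vec v\|_R\le P\rho$.

Now differentiate \eqref{orth}. If $\dot\theta=\w$ and $\dot\eps=0$, the derivative of $\Lambda\vec v$ is given by \eqref{ode} with $j=-J$ and $F=g(\Phi+v)-g(\Phi)-g'(\Phi)v$, and the terms with $J$ cancel against the derivative of $\xi$. The remaining terms are linear in $(\dot\theta-\w,\dot\eps)$, with a matrix that is invertible by \eqref{nondeg}. Thus
\begin{equation}\label{mod}
|\dot\theta-\w|+|\dot\eps|\le P\|\vec v\|_R^2+O(\eps^\infty)\|\vec v\|_R\le P\rho\|\vec v\|_R .
\end{equation}

Let $E_R(t)$ be the energy of $u$ in $[0,R]$ and $\cF=-u_tu_x|_{x=R}$ the outward flux, so that $\dot E_R=-\cF$. The term of $E_R$ that is linear in $\vec v$ equals $\w\Lambda_1\vec v+O(\delta)$. Hence
\begin{equation}\label{ER}
E_R(t)=\cE(\eps(t))+O\big(P\|\vec v\|_R^2+P\delta\big).
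\end{equation}
The standard energy estimate for $u-\Phi$, with parameters frozen at time $t'$, gives
\begin{equation}\label{short}
\|\vec v(t)\|_+\le P\big(\|\vec v(t')\|_++\delta\big),\qquad 0\le t-t'\le1 .
\end{equation}

\subsection{Estimates that are uniform in time}

Let $\vartheta(t)$ rise smoothly from $0$ to $1$ on $[0,1]$. With $\delta=\delta(\eps(t))$ we put
\[
a=\cB(\vartheta u),\qquad A=\|a\|_{L^2(0,T)},\qquad D=\|\delta\|_{L^2(0,T)},\qquad \rho_0=\sup_{0\le t\le1}\|\vec v\|_R,
\]
and $K=\rho_0+A+D$. Let $\chi_l(t)=\chi_*(t/S-l)$.

\begin{Proposition}\label{prop.interior}
Assume \eqref{hyp} with $T\ge1$, and let $\bar\eps=\max\eps(t)$. Then
\begin{equation}\label{err}
\int_0^T\|\vec v\|_R^2\,dt+\sup\|\vec v\|_R^2\le PK^2,\qquad
\sup\|\vec v\|_R\le P\big(\rho_0+A+S\delta(\bar\eps)\big).
\end{equation}
If $W=\sum_{l=l_1}^{l_2}\chi_l^2$ with $1\le l_1\le l_2\le T/S-1$, and $D_W^2=\int W\delta^2\,dt$, then
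\begin{equation}\label{fluxW}
\Big|\int W\cF\,dt-4\Gamma D_W^2\Big|\le C\Big(\frac{D_W^2}{|\log\bar\eps|}+D_WA+\bar\eps^2A^2\Big)+PS^{-1/2}K^2 .
\end{equation}
If $0\le t_1\le t_2\le T$ and $D_{12}^2=\int_{t_1}^{t_2}\delta^2\,dt$, then
\begin{equation}\label{balance}
\big|\cE(\eps(t_1))-\cE(\eps(t_2))-4\Gamma D_{12}^2\big|\le C\Big(\frac{D_{12}^2}{|\log\bar\eps|}+D_{12}A+\bar\eps^2A^2\Big)+S^{-1/3}(1+D^2).
\end{equation}
\end{Proposition}

\begin{proof}
(a) \emph{Frozen parameters.} For $l\ge0$ let $I_l=[lS,(l+1)S]\cap[0,T]$, and let
\[
d_l=\Big(\int_{I_l}\|\vec v\|_R^2\,dt\Big)^{1/2}+\sup_{I_l}\|\vec v\|_R,\qquad \Delta_l=\|\delta\|_{L^2(I_l)} .
\]
Quantities with index $-1$ are zero or empty. Let $v^l=u-\Phi^l$, where $\Phi^l$ is the packet with constant amplitude $\eps_l=\eps(lS)$ and phase $\theta(lS)+\w(\eps_l)(t-lS)$. Let $\Lambda^l$ and $\cT^l$ be the corresponding operators. By \eqref{mod} and \eqref{orth}, on $I_{l-1}\cup I_l$ we have $\delta=(1+O(S^{-8}))\delta(\eps_l)$ and
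\[
\|\vec v^{\,l}-\vec v\|_R\le S^{-8}(d_{l-1}+d_l),\qquad|\Lambda^lv^l|\le P\delta+S^{-8}(d_{l-1}+d_l).
\]

(b) \emph{Error bound.} For $l\ge1$ let $\chi$ rise from $0$ to $1$ on $[(l-1)S+1,lS]$, with derivatives $O(1/S)$. We apply Lemma~\ref{lem.causal} on $I_{l-1}\cup I_l$ to $\chi v^l$, cut off at some later time. The first component of $\cT^l(\chi v^l)$ consists of quadratic terms and terms with derivatives of $\chi$. Its norm is at most $PS^{-1}(d_{l-1}+d_l)$. The second component is $-\chi J$. By \eqref{B}, the third is
\begin{equation}\label{comm}
\chi a+\chi'u(t,R)+\int_0^\infty\beta(s)\big(\chi(t-s)-\chi(t)\big)(\vartheta u)(t-s,R)\,ds-\cB(\chi\Phi^l).
\end{equation}
The kernel is bounded by $C\langle s\rangle^{-3/2}\min(1,s/S)$, whose integral is $O(S^{-1/2})$. Moreover $|u(t,R)|\le C\|\vec v\|_R+\delta^2$, and the last term is $O(\delta^2)$. For $l=0$ we take $\chi=\vartheta$, which produces an additional term $P\rho_0$. Altogether,
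\begin{align*}
d_l\le{}& P\big(\rho_0\mathbf 1_{l=0}+\|a\|_{L^2(I_{l-1}\cup I_l)}+\Delta_{l-1}+\Delta_l\big)\\
&+PS^{-1/2}\sum_{l'\le l}\langle l-l'\rangle^{-3/2}(d_{l'}+\Delta_{l'}).
\end{align*}
The convolution has norm less than $\frac12$ on both $\ell^2$ and $\ell^\infty$. This proves \eqref{err}.

(c) \emph{Flux.} We apply Lemma~\ref{lem.flux} to $\chi_lv^l$. Its $X$ norm is at most $P(d_{l-1}+d_l)$ by \eqref{trace}, and its interior source is smaller than this bound by a factor $1/S$. As in \eqref{comm}, $\cB(\chi_lv^l)=\chi_la+e_l$. Since $\sum_l|\chi_l(t-s)-\chi_l(t)|^2\le C\min(1,s/S)^2$, the inequalities of Minkowski and Young give $\sum_l\|e_l\|_{L^2(\IR)}^2\le PS^{-1}K^2$. The flux of $\chi_lv^l$ differs from $\int\chi_l^2\cF\,dt$ by at most $PS^{-1}(d_{l-1}+d_l+\Delta_l)^2$. Summation over $l$ and the Cauchy--Schwarz inequality yield \eqref{fluxW}.

If $t_2-t_1\le6S$, then \eqref{balance} follows from \eqref{mod}. Otherwise choose $W$ supported in $[t_1,t_2]$ and equal to $1$ on $[t_1+3S,t_2-3S]$. By \eqref{ER} and \eqref{mod},
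\[
\int W\cF\,dt=\int W'E_R\,dt=\cE(\eps(t_1))-\cE(\eps(t_2))+O(\rho).
\]
Since $D_W^2=D_{12}^2+O(\rho)$, \eqref{balance} follows from \eqref{fluxW}.
\end{proof}

\section{Bounds for the incoming wave}\label{sec.incoming}

\begin{Lemma}\label{lem.linear.ext}
Let $U$ vanish for $t\le0$ and be a finite-energy solution of $U_{tt}-U_{xx}+U=H$ on $x\ge R$. Then, with all norms taken over $0\le t\le T$ and $x\ge R$,
\[
\|\cB U\|_{L^2}\le\|H\|_{L^1_xL^2_t}\qquad\text{and}\qquad\|\cB U\|_{L^2}\le C\|H\|_{L^1_tL^2_x}.
\]
\end{Lemma}

\begin{proof}
We may cut $U$ off after time $T$. For $\im\Omega>0$, integration by parts gives $\widehat{\cB U}=\int_R^\infty e^{-\kappa(x-R)}\hat H\,dx$. The multipliers $e^{-\kappa(x-R)}$ are holomorphic and bounded by $1$ in the upper half-plane. They thus define causal contractions of $L^2_t$, which proves the first bound.

The formula also shows that $\cB U$ depends only on $H$. We may therefore take $U$ odd about $x=R$, and then $\cB U=U_x(\cdot,R)$. For a free wave with data $(0,h)$, Plancherel's identity in $t$ gives $\|U_x(\cdot,R)\|^2_{L^2(\IR)}\le C\int|k|\langle k\rangle^{-1}|\hat h(k)|^2\,dk$. Duhamel's formula proves the second bound.
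\end{proof}

On the whole line we use a virial identity, following \cite{KMM}. Let $\zeta\ge0$ be smooth with bounded derivatives, equal to $0$ for $x\le R-1$ and to $e^{-(x-R)/S}$ for $x\ge R$. Put $\varphi(x)=\int_0^x\zeta^2$, so that $\varphi(\infty)=S/2+O(1)$, and
\[
\cM(t)=-\frac1{\varphi(\infty)}\int\Big(\varphi u_x+\frac12\varphi'u\Big)u_t\,dx .
\]
This is essentially the momentum in $x>R$, and $|\cM|\le C\|\vec u\|^2_{[R-1,\infty)}$.

\begin{Lemma}\label{lem.virial}
Let $u$ solve \eqref{KG} and satisfy \eqref{hyp} with $T\ge1$. Suppose that $\|\vec u(t)\|_{[R-1,R+S^2]}\le2\rho$ on $[0,T]$, and let $\rho_1=\rho_0+\sup_{0\le t\le1}\|\vec u\|_{[R,R+S]}$. Then, with a constant $c_0>0$,
\[
c_0A^2\le\cM(T)-\cM(0)+S^{-1/2}D^2+S^2\rho_1^2 .
\]
\end{Lemma}

\begin{proof}
Let $w=\zeta u$ and $\mathcal W=\int_R^\infty w_x^2\,dx$. Integration by parts gives
\begin{align*}
\varphi(\infty)\dot\cM&=\int\varphi'u_x^2-\frac14\int\varphi'''u^2-\int\varphi'\Big(\frac12ug(u)-\int_0^ug\Big)\\
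&\ge\mathcal W-C\|\vec u\|^2_{[R-1,R]}-C\int_R^\infty\zeta^2u^4 .
\end{align*}
Let $\mathcal Q=\int_R^{R+S^2}\zeta^2u^4=\int_R^{R+S^2}\zeta^{-2}w^4$. Since $(\zeta^{-2})'=2\zeta^{-2}/S$ and $|u|\le C\rho$ on this interval,
\[
\mathcal Q\le CSe^{-2S}+2S\int_R^{R+S^2}\zeta^{-2}|w^3w_x|\le CSe^{-2S}+CS\rho\,\mathcal Q^{1/2}\mathcal W^{1/2}.
\]
The region $x>R+S^2$ contributes at most $Ce^{-2S}$, and $CSe^{-2S}\le\delta^2$. The quartic term is therefore at most $\frac12\mathcal W+\delta^2$. With \eqref{err} we find
\[
\int_0^T\mathcal W\,dt\le2\varphi(\infty)\big(\cM(T)-\cM(0)\big)+PK^2 .
\]
On $[R,R+S]$ we have $|w|\le|u(t,R)|+(S\mathcal W)^{1/2}$ and $u_x=w_x/\zeta+u/S$. Hence
\[
\mathcal G^2:=\int_0^T\!\!\int_R^{R+S}\big(u_x^2+S^{-2}u^2\big)\,dx\,dt\le C\int_0^T\mathcal W\,dt+PK^2 .
\]
Let $\eta_S$ be a cutoff on scale $S$ that equals $1$ near $R$ and vanishes for $x\ge R+S$. We apply the first bound of Lemma~\ref{lem.linear.ext} to $U=\eta_S\vartheta u$. Its source is
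\[
H=\eta_S\big(\vartheta g(u)+2\vartheta'u_t+\vartheta''u\big)-\vartheta\big(2\eta_S'u_x+\eta_S''u\big).
\]
This gives $A\le S^{1/2}\|H\|_{L^2}\le C(S^{-1/2}\mathcal G+S^{1/2}\rho_1)$. We insert the bound for $\mathcal G$ and absorb the term $PS^{-1}A^2$.
\end{proof}

\section{Proof of the decay law}\label{sec.proofs}

\subsection{Proof of Theorem~\ref{thm.line}}

(a) Consider a time interval $[t_1,t_2]\subset[0,T)$ on which $h/2\le\eps(t)\le2h$. Take $R=8h^{-3}$ and $p=4$. Fix an integer $N$ so large that $(2h)^N\le\rho$ and $(2h)^{-N}\ge R+S^2$ for all small $h$. If $t_2-t_1\ge1$, then Proposition~\ref{prop.interior} and Lemma~\ref{lem.virial} apply on this interval. The adjusted parameters differ from the given ones by at most $P\rho$, so we may use the given ones in the conclusions.

Let $\mathfrak p(t)=-\int_{\eps(t)^{-3}}^\infty u_tu_x\,dx$. Then $|\mathfrak p|\le CE$, and $\cM=\mathfrak p+O(\rho)$ by \eqref{tube}. Denote increments from $t_1$ to $t_2$ by square brackets. We obtain
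\begin{align}
\big|[\cE]+4\Gamma D^2\big|&\le\Gamma D^2+C(DA+h^2A^2)+h^6,\label{one}\\
c_0A^2&\le[\mathfrak p]+h^6(1+D^2).\label{two}
\end{align}
By Assumption~\ref{ass.stokes}, $\Gamma>0$. Adding a large multiple of \eqref{two} to the upper bound for $D^2$ from \eqref{one}, we get
\begin{equation}\label{three}
\Gamma D^2+A^2\le-[\cE]+C_1[\mathfrak p]+Ch^6
\end{equation}
with a constant $C_1$ that is the same for all such intervals.

(b) Let $T'<T$. Starting from $0$, cut $[0,T']$ each time $\eps$ has doubled or halved since the previous cut. This gives finitely many intervals, and on each we let $h$ be the initial value of $\eps$. Every interval except the last has length at least $1$, by \eqref{mod}, and satisfies $|[\cE]|\ge h$. Then \eqref{one} gives $D^2+A^2\ge ch$, so the term $Ch^6$ in \eqref{three} can be absorbed. The increments of $\cE$ and $\mathfrak p$ telescope. The last interval leaves an additional error of at most $Ch^6$, and $\eps(t)\le CE$ by \eqref{tube}. Hence $\int_0^{T'}\delta^2\,dt\le CE$, which proves item~1.

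(c) Put $\ell(t)=2\sqrt2\pi/\eps(t)$, so that $\delta^2=e^{-\ell}$. Suppose that $Y=\ell(t)>\ell(0)+k$, where $k$ is a large constant. Let $t_2\le t$ be the first time with $\ell=Y$, and let $t_1$ be the last earlier time with $\ell=Y-k$. Part (a) applies to $[t_1,t_2]$ with $h=\eps(t_2)$, and this interval has length at least $1$ by \eqref{mod}. By \eqref{three}, $A+D\le C$. Since $|[\cE]|\ge ckh^2$, \eqref{one} gives $ckh^2\le C(D+h^2)$. For large $k$ it follows that $D\ge h^2$. On the other hand $D^2\le te^{k-Y}$. Thus $Y-4\log Y\le\log t+C$, which proves item~2.

For item 3, let $\mathcal Z=\{t\ge1:\ell(t)<\log t\}$. Then $\int_{\mathcal Z}dt/t\le\int e^{-\ell}\,dt\le CE$. Outside $\mathcal Z$, item~2 gives the assertion. \qed

\subsection{Proof of Corollary~\ref{cor.life}}

Before $T_*$ the minimizing phase is unique and continuous. Item 1 of Theorem~\ref{thm.line}, with $\eps(t)=\eps_0$ and $E\le C\eps_0$, gives the upper bound.

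For the lower bound let $r=\eps_0^N$, and suppose that $T_*\le r^6\delta(\eps_0)^{-2}$. Take $R=8\eps_0^{-3}$, so that $r\le\rho$. We use the adjusted parameters on $[0,T_*]$ and put $Z(t)=\|\vec v(t)\|_+^2$. Then $Z\le Pr^2$, $Z(0)\le Pr^6$ and $D^2\le2r^6$. The energy $E_{\rm ext}$ in $x\ge R$ is comparable to $\|\vec u\|^2_{[R,\infty)}$, and $E_R+E_{\rm ext}$ is constant. By \eqref{ER} it follows that $|\eps(t)-\eps_0|\le Pr^2$.

We first claim that
\begin{equation}\label{growth}
Z(t)\le PZ(t')+r^4\qquad\text{for }0\le t-t'\le S^2 .
\end{equation}
By \eqref{short} we may assume $t-t'\ge1$. On $[t',t]$, the second bound of Lemma~\ref{lem.linear.ext} and \eqref{short} give $K^2\le PZ(t')+r^5$, because the nonlinearity contributes at most $PS^2r^3$ to $A$. Now \eqref{err} bounds $\|\vec v(t)\|_R$, and together with \eqref{mod} and \eqref{ER} it bounds the change of $E_{\rm ext}$ by $PK^2+r^6$. This proves \eqref{growth}.

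Let $Z_l$ be the minimum of $Z$ on $I_l$, and let $A_l=\|a\|_{L^2(0,(l+1)S)}$. Let $l\ge1$ and $(l+2)S\le T_*$. For $W=\chi_1^2+\dots+\chi_l^2$, the integral $\int W\cF=-\int W'E_{\rm ext}$ is an average of $E_{\rm ext}$ over $I_l$ minus an average over $I_0$, with weights $O(1/S)$. We use \eqref{fluxW} and \eqref{err} on $[0,(l+1)S]$, and \eqref{growth} on $I_0$, to obtain
\[
Z_l\le C(r^3+\eps_0^2A_l^2).
\]
Lemma~\ref{lem.virial}, applied up to the time at which $Z=Z_{l+1}$ in $I_{l+1}$, gives $A_l^2\le C(Z_{l+1}+r^3)$. Hence $Z_l\le Cr^3+\eps_0Z_{l+1}$. After $N$ iterations, $Z_l\le Pr^3$ whenever $(l+N+1)S\le T_*$.

So there is a time $t'\in[0,T_*]$ with $T_*-t'\le(N+3)S$ and $Z(t')\le Pr^3$, possibly $t'=0$. By \eqref{growth}, $Z(T_*)\le Pr^3$. The distance in the definition of $T_*$ is then at most $Pr^{3/2}<r$, which is a contradiction. \qed

\subsection{Proof of Theorem~\ref{thm.slab}}

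Take $R=L$, $p=q+1$ and $N=30N_1$. Let $T$ be the supremum of the times up to which the parameters defined by \eqref{orth} exist, with $\|\vec v\|_R\le\rho$ and $L^{-1/3}\le\eps\le2\eps_0$. By \eqref{short}, $T\ge1$. The equation is linear for $x>R$. Thus Lemma~\ref{lem.linear.ext} and \eqref{short} give $\rho_0+A\le PL^{-N}$ on every finite interval $[0,T']$ with $1\le T'\le T$. The second bound in \eqref{err} yields $\|\vec v\|_R\le L^{-N/2}<\rho$.

By \eqref{balance} on $[0,T']$ we have $D^2\le C\eps_0$. Since $\delta$ is bounded below, $T$ is finite. Let $\alpha=1/|\log\eps_0|$. By \eqref{balance} and \eqref{energy},
\begin{equation}\label{final}
\eps(t_1)-\eps(t_2)=(1+O(\alpha))\,\Gamma\int_{t_1}^{t_2}\delta^2\,dt+O(L^{-2}),\qquad0\le t_1\le t_2\le T .
\end{equation}
In particular $\eps<2\eps_0$ throughout, and so $\eps(T)=L^{-1/3}$.

Let $\mathcal H(\eps)=\eps^2\delta(\eps)^{-2}/(2\sqrt2\pi\Gamma)$, so that $\mathcal H'=-(1+O(\eps))/(\Gamma\delta^2)$. Divide $[0,t]$ into intervals on which $\Gamma\int\delta^2\,dt=1/L$, and a last interval on which this integral is smaller. On each of them $\eps$ varies by $O(1/L)=O(\eps^3)$, so $\delta^2$ is constant up to a factor $1+O(\eps)$. By \eqref{final}, the increment of $\mathcal H$ over a complete interval is $1+O(\alpha)$ times its length. On the last interval, both the length and the increment are $O(\eps\mathcal H(\eps(t)))$. Summing, and using $|\eps(0)-\eps_0|\le PL^{-N}$, we get
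\[
\mathcal H(\eps(t))=(1+O(\alpha))\big(\mathcal H(\eps_0)+t\big).
\]
This is \eqref{exact}. \qed

\begin{thebibliography}{99}\small

\bibitem{BJL} J. Baumstark, T. Jahnke and C. Lubich, Polarized high-frequency wave propagation beyond the nonlinear Schr\"odinger approximation, \emph{SIAM J. Math. Anal.} 56 (2024).

\bibitem{CL} M. Colin and D. Lannes, Short pulses approximations in dispersive media, \emph{SIAM J. Math. Anal.} 41 (2009).

\bibitem{CM} S. Cuccagna and M. Maeda, The asymptotic stability on the line of ground states of the pure power NLS with $0<|p-3|\ll1$, \emph{J. Funct. Anal.} (2025).

\bibitem{FFHM} G. Fodor, P. Forg\'acs, Z. Horv\'ath and M. Mezei, Computation of the radiation amplitude of oscillons, \emph{Phys. Rev. D} 79 (2009).

\bibitem{GGSZ} O. M. L. Gomide, M. Guardia, T. M. Seara and C. Zeng, On small breathers of nonlinear Klein--Gordon equations via exponentially small homoclinic splitting, \emph{Invent. Math.} 240 (2025), 661--777. Theorem numbers refer to arXiv:2107.14566.

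\bibitem{GS} M. D. Groves and G. Schneider, Modulating pulse solutions for a class of nonlinear wave equations, \emph{Comm. Math. Phys.} 219 (2001).

\bibitem{Kaup} D. J. Kaup, Perturbation theory for solitons in optical fibers, \emph{Phys. Rev. A} 42 (1990).

\bibitem{KSM} P. Kirrmann, G. Schneider and A. Mielke, The validity of modulation equations for extended systems with cubic nonlinearities, \emph{Proc. Roy. Soc. Edinburgh Sect. A} 122 (1992).

\bibitem{KM} M. Kowalczyk and Y. Martel, Asymptotic analysis of small energy breathers for the nonlinear Klein--Gordon equation, arXiv:2511.20553.

\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022), 2133--2167.

\bibitem{Lu} N. Lu, Small generalized breathers with exponentially small tails for Klein--Gordon equations, \emph{J. Differential Equations} 256 (2014).

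\bibitem{Ma} Y. Martel, Asymptotic stability of solitary waves for the 1D cubic-quintic Schr\"odinger equation with no internal mode, arXiv:2110.01492.

\bibitem{PKA} D. E. Pelinovsky, Yu. S. Kivshar and V. V. Afanasjev, Internal modes of envelope solitons, \emph{Physica D} 116 (1998).

\bibitem{SK} H. Segur and M. D. Kruskal, Nonexistence of small-amplitude breather solutions in $\phi^4$ theory, \emph{Phys. Rev. Lett.} 58 (1987), 747--750.

\bibitem{SW} A. Soffer and M. I. Weinstein, Resonances, radiation damping and instability in Hamiltonian nonlinear wave equations, \emph{Invent. Math.} 136 (1999).

\bibitem{Wr} J. D. Wright, A simple model of radiating solitary waves, arXiv:2202.06339.

\end{thebibliography}

\end{document}
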